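\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Shifts of plurisubharmonic functions]{Sharp large deviations for shifts of plurisubharmonic functions with several frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the exponential large deviation theorem of Goldstein and Schlag for shifts of a subharmonic function from the circle to tori of any dimension. For each plurisubharmonic function and almost every frequency vector, the deviation sets of the Birkhoff averages are exponentially small. The exact rate is given by the integrability exponent of the function on the real torus. In dimension at least two, no frequency works for all functions. The proof combines oscillation estimates and Bergman kernels with an approximate independence theorem for translates of semialgebraic sets. We also compute the H\"older exponent at zero energy of the density of states of chiral multi-frequency Jacobi matrices.
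\end{abstract}

\maketitle

\section{Introduction}

Let $u\not\equiv-\infty$ be plurisubharmonic (psh) on a connected neighbourhood of $\T^d=\R^d/\Z^d$ in $\C^d/\Z^d$. The basic example is $u=\log|f|$ with $f$ real-analytic. We write $|E|$ for Lebesgue measure and $\av u$ for the mean of $u$ over $\T^d$. Given a frequency $\omega\in\T^d$, put
$$
S_nu(x):=\sum_{k=0}^{n-1}u(x+k\omega),\qquad
E_n(t):=\{x\in\T^d: |S_nu(x)-n\av u|>t\}.
$$
Bounds for $|E_n(t)|$ are the starting point of the nonperturbative theory of quasi-periodic operators \cite{BG,B05}.

For $d=1$, Goldstein and Schlag \cite{GS} proved the exponential estimate
\begin{equation}\label{eq:GS}
|E_n(\delta n)|\le e^{-c\delta n+o(n)}
\end{equation}
for bounded subharmonic functions and strongly Diophantine $\omega$. They used it to obtain H\"older continuity of the integrated density of states. For $d\ge2$, the estimates of \cite{BG,GS,B05} give only $\exp(-n^{\alpha})$ with a small $\alpha>0$. So does their extension to unbounded psh functions by Duarte and Klein \cite{DK}. This loss is the reason why those works reach only a weak H\"older modulus of continuity.

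We determine to what extent \eqref{eq:GS} holds with several frequencies. The answer involves the \emph{real integrability exponent}
$$
c(u):=\sup\Big\{s\ge0:\int_{\T^d}e^{-su}<\infty\Big\}\in(0,\infty].
$$

\begin{theorem}\label{th:main}
There is $\sigma=\sigma(d)>0$ with the following property. For every $u$ as above, assertions {\rm(1)} and {\rm(2)} hold for almost every $\omega\in\T^d$.
\begin{enumerate}
\item If $0<s<c(u)$ and $n\ge n_0(u,\omega,s)$, then
$$
|E_n(t)|\le\exp(-st+n^{1-\sigma})\qquad\text{for all } t\ge0.
$$
\item For every $\delta>0$,
$$
\limsup_{n\to\infty}\frac1n\log|E_n(\delta n)|=-c(u)\,\delta .
$$
\end{enumerate}
On the other hand:
\begin{enumerate}
\setcounter{enumi}{2}
\item If $d\ge2$ and $\omega$ is any frequency with dense orbit, then there is a real-analytic $f$ such that $u=\log|f|$ satisfies $c(u)=1$ and $\frac1n\log|E_n(\delta n)|\to0$ for every $\delta>0$.
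\end{enumerate}
\end{theorem}

\textbf{Remark}: (i) By (1), the sum $S_nu$ has the same integrability exponent as each of its terms. H\"older's inequality would give only $c(u)/n$.

(ii) By (3), the exceptional set of frequencies must depend on $u$ when $d\ge2$. No Diophantine condition can replace ``almost every''.

(iii) The function $u$ is fixed before $\omega$ is chosen. The logarithmic norms of Schr\"odinger transfer matrices depend on $\omega$, so the theorem does not apply to them. In particular, we do not prove H\"older continuity of the density of states of multi-frequency Schr\"odinger operators.

\medskip

The main new tool is the following. A subset of $\R^q$ has \emph{complexity} at most $D$ if it is a Boolean combination of sign conditions on at most $D$ polynomials of degree at most $D$. The complexity of a subset of $\T^d$ is that of its preimage in $[0,1]^d$.

\begin{theorem}\label{th:indep}
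Let $D\ge2$, let $Y_1,\dots,Y_r\subset\T^d$ have complexity at most $D$, and let $k_1,\dots,k_r$ be distinct integers in $[-D,D]$. Put $\mu_i:=\max\{|Y_i|,e^{-D}\}$. Then, for $\omega$ outside a set of measure at most $1/D$,
$$
\big|\{x\in\T^d: x+k_i\omega\in Y_i,\ 1\le i\le r\}\big|\le D^{C}\mu_1\cdots\mu_r,
$$
where $C$ depends only on $d$ and $r$.
\end{theorem}

For $r=2$ this follows from Fubini's theorem. For $r\ge3$ the inequality can fail after averaging in $\omega$, so that argument is not available.

Semialgebraic elimination of frequencies goes back to Bourgain and Goldstein \cite{BG}. Bourgain \cite{B07} treated several visits to a small set at times of widely separated sizes; see also \cite{GSV}. Theorem \ref{th:indep} needs no separation and gives the product of the measures. Our use of semialgebraic sections and their Jacobians is close to the proof of the polynomial Wolff axioms by Katz and Rogers \cite{KR}.

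To pass from semialgebraic sets to psh functions we use Demailly's approximation by Bergman kernels \cite{De}. The error is controlled by Brudnyi's local inequality \cite{Br}. As in the treatment of upper oscillation by Chen and Wang \cite{CW}, we bound oscillation by increments of the supremum over concentric sets, and bound these increments by convexity in the logarithm of the radius.

Here is an application. Let $a,b\not\equiv0$ be real-analytic on $\T^d$, and define operators on $\ell^2(\Z)$ and $\ell^2(\Z)^2$ by
$$
(T_x\psi)(k):=a(x+k\omega)\psi(k)+b(x+k\omega)\psi(k+1),\qquad
H_x:=\begin{pmatrix}0&T_x^*\\ T_x&0\end{pmatrix}.
$$
Thus $H_x$ is a Jacobi matrix with zero diagonal and alternating off-diagonal entries. Let $T_{x,L}$ be the $L\times L$ section of $T_x$. The density of states $\mathcal N$ of $H_x$ is the weak limit of the $x$-averaged empirical distribution of the singular values of $T_{x,L}$, taken with both signs.

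\begin{theorem}\label{th:dos}
Suppose $\av{\log|a|}>\av{\log|b|}$. Then for almost every $\omega$,
$$
\liminf_{h\to0+}\frac{\log\mathcal N([-h,h])}{\log h}=c(\log|a|).
$$
\end{theorem}

\section{An instructive example}

We begin with part (3) of Theorem \ref{th:main}. It exhibits the obstacle that is absent on the circle: one orbit can meet the zero set of an analytic function infinitely often.

Put $f_0(x)=\sin2\pi x_1$. Suppose that $f_j$ vanishes at $k_1\omega,\dots,k_j\omega$, where $0<k_1<\dots<k_j$. Suppose also that $f_j-f_0$ depends only on $x_2$, is real on $\T^d$, and has modulus less than $1/2$ there. Let
$$
p_j(x_2):=\prod_{i\le j}\big(1-\cos2\pi(x_2-k_i\omega_2)\big).
$$
There is $y\in\T^d$ with $f_j(y)=0$ and $p_j(y_2)\ne0$. Choose a large $k_{j+1}$ with $k_{j+1}\omega$ so close to $y$ that $\varepsilon_j:=f_j(k_{j+1}\omega)/p_j(k_{j+1}\omega_2)$ satisfies
$$
|\varepsilon_j|\sup_{|{\rm Im}\,\zeta|\le1}|p_j(\zeta)|\le2^{-j-2}.
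$$
Set $f_{j+1}:=f_j-\varepsilon_jp_j$. The limit $f$ is real-analytic and vanishes at every $k_j\omega$. Since $\partial f/\partial x_1\neq0$ on its real zero set, $u=\log|f|$ has $c(u)=1$.

Unique ergodicity, applied to the continuous functions $\max\{u,-j\}$, gives $\sup_xS_nu\le n\av u+o(n)$. Fix $M$. If $|x|\le e^{-2\delta n/M}$, then each of the terms with index $k_1,\dots,k_M$ is at most $-2\delta n/M+O(1)$. Applying the uniform upper bound to the terms after $k_M$, we get
$$
S_nu(x)\le n\av u-2\delta n+o(n).
$$
Hence $\liminf\frac1n\log|E_n(\delta n)|\ge-2d\delta/M$. As $M$ is arbitrary, (3) follows.

\section{Proof of Theorem \ref{th:main}}

We prove (1) and (2) using Theorem \ref{th:indep}, which is established independently in the next section. After subtracting a constant, we may assume that $u\le0$ on
$$
\Omega:=\{z\in\C^d/\Z^d:|{\rm Im}\,z_j|<\rho,\ 1\le j\le d\}
$$
for some $\rho<1/2$.

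\subsection{Oscillation on real balls}

For real $x$, let $B(x,r)$ be the ball in $\C^d$ and let $I(x,r):=B(x,r)\cap\R^d$. Put $\kappa:=5d$. The next lemma is a form of Brudnyi's inequality \cite{Br}; a proof is given in the Appendix.

\begin{lemma}\label{lm:JN}
Let $v\not\equiv-\infty$ be psh on $B(x,\kappa r)$. Put $M:=\sup_{B(x,r)}v$ and suppose $v\le M+J$, where $J>0$. Then
$$
\frac1{|I(x,r)|}\int_{I(x,r)}\exp\frac{M-v}{C_0J}\le C_0,\qquad C_0=C_0(d).
$$
\end{lemma}

Set
$$
\Phi(x,r):=\sup_{B(x,r)}u,\qquad J(x,r):=\Phi(x,\kappa r)-\Phi(x,r).
$$
Since $\Phi\le0$ is convex and nondecreasing in $\log r$,
\begin{equation}\label{eq:J}
J(x,r)\le\frac{\log\kappa}{\log(\rho/r)}\,|\Phi(x,r)|,\qquad r\le\rho/\kappa.
\end{equation}
Lemma \ref{lm:JN}, applied to finitely many balls, shows that $c(u)>0$ and $u\in L^1(\T^d)$. By Jensen's inequality it also gives
\begin{equation}\label{eq:realsup}
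\sup_{I(x,r)}u\ge\Phi(x,r)-C_1J(x,r),\qquad C_1=C_1(d).
\end{equation}

Call $\omega$ \emph{Diophantine} if ${\rm dist}(k\cdot\omega,\Z)\ge c_\omega|k|^{-d-1}$ for some $c_\omega>0$ and all $k\in\Z^d\setminus\{0\}$. Almost every $\omega$ is Diophantine.

\begin{lemma}\label{lm:uniform}
There is $\gamma=\gamma(d)>0$ such that, for Diophantine $\omega$, all large $n$, all $x\in\T^d$ and $0<\eta\le1/n$,
\begin{align}
S_nu(x)&\le n\av u+Cn^{1-\gamma},\label{eq:up}\\
\sum_{k=0}^{n-1}\ \sup_{I(x+k\omega,\eta)}u&\ge n\av u-Cn^{1-\gamma}\log(1/\eta).\label{eq:low}
\end{align}
Here $C$ depends only on $u$ and $\omega$.
\end{lemma}

\begin{proof}
For smooth $\psi$ on $\T^d$, Fourier expansion gives
\begin{equation}\label{eq:smooth}
|S_n\psi-n\av\psi|\le C\|\psi\|_{C^{2d+2}}.
\end{equation}
Let $u_\varepsilon\ge u$ be the usual radial mollification of $u$ in $\C^d$. Near $\T^d$ its derivatives of order $j$ are $O(\varepsilon^{-2d-j})$. The function $y\mapsto\int_{\T^d}u(x+iy)\,dx$ is finite and convex, hence locally Lipschitz. Therefore $\av{u_\varepsilon}\le\av u+C\varepsilon$. Also $\Phi(x,r)\le u_\varepsilon(x)+Cr\varepsilon^{-2d-1}$.

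In the other direction, $\Phi(\cdot,r)$ is at least the convolution of $u|_{\T^d}$ with a real mollifier supported in $I(0,r)$, and this convolution has mean $\av u$. Put $q:=4d+2$ and
$$
G(\tau):=\sum_{k<n}\Phi(x+k\omega,e^{-\tau}).
$$
By \eqref{eq:smooth},
$$
-Cr^{-q}\le G(\log 1/r)-n\av u\le C\big(n\varepsilon+nr\varepsilon^{-2d-1}+\varepsilon^{-q}\big).
$$
Take $\alpha:=1/(4q)$, $\gamma:=\alpha/(2d+2)$ and $\varepsilon:=n^{-\gamma}$. Then
$$
|G(\tau)-n\av u|\le Cn^{1-\gamma}\qquad\text{for }\tau=\alpha\log n\text{ and }\tau=2\alpha\log n.
$$
Since $S_nu(x)\le G$, this proves \eqref{eq:up}.

The function $G$ is convex and nonincreasing, so its slope on $[2\alpha\log n,\infty)$ lies in $[-Cn^{1-\gamma},0]$. Hence
$$
G(\log1/\eta)\ge n\av u-Cn^{1-\gamma}\log(1/\eta),\qquad
\sum_{k<n}J(x+k\omega,\eta)\le Cn^{1-\gamma}.
$$
Now \eqref{eq:low} follows from \eqref{eq:realsup}.
\end{proof}

\subsection{A semialgebraic model}

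For $W\subset\T^d$, let $W^\eta$ denote its closed $\eta$-neighbourhood.

\begin{proposition}\label{pr:model}
For every large integer $N$ there are a function $g:\T^d\to\R$ and a set $W\subset\T^d$ with the following properties, where $C=C(d)$ and $0<\eta\le N^{-50}$.
\begin{enumerate}
\item[(a)] $g\ge u-1/N$ everywhere.
\item[(b)] $|\{u<g-1/N\}|\le e^{-N^2}$.
\item[(c)] If $x\notin W^\eta$, then $g(x)\ge\sup_{I(x,\eta)}u-2/N$.
\item[(d)] The sublevel sets of $g$ and the sets $W^\eta$ have complexity at most $N^C$, and $|W^\eta|\le N^C\eta$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof $C'$ denotes constants depending only on $u$, $\rho$ and $d$. Let $m:=N^{16}$ and let $K(z,w)$ be the Bergman kernel of $\Omega$ with weight $e^{-2mu}$. The exponential map identifies $\Omega$ with a bounded product of annuli, and changes volume by a bounded factor.

The Ohsawa--Takegoshi theorem \cite{OT} for a point says that, if $u(x)>-\infty$, there is a holomorphic $F$ on $\Omega$ with $F(x)=1$ and $\int_\Omega|F|^2e^{-2mu}\le C'e^{-2mu(x)}$. Together with the mean value inequality, this gives Demailly's bounds \cite{De}:
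\begin{equation}\label{eq:Dem}
\frac1{C'}\,e^{2mu(x)}\le K(x,x)\le C'r^{-2d}e^{2m\Phi(x,r)},\qquad x\in\T^d,\ r\le\rho.
\end{equation}

The weight is at least $1$. Hence the holomorphic function $z\mapsto K(z,\bar z)$ is bounded by $C'$ on $\{|{\rm Im}\,z_j|<\rho/2\}$, uniformly in $m$. Truncating its Chebyshev expansion and adding a constant, we find a real polynomial $P$ of degree at most $C'm^2$ with
$$
e^{-m^2}\le P(x)-K(x,x)\le3e^{-m^2},\qquad x\in[-1,2]^d.
$$
Put $g:=\frac1{2m}\log P$ on this cube. We regard $g$ as a function on $\T^d$ by using representatives in $[0,1)^d$. On the whole cube we have $|g|\le m$ and $g\ge u-C'/m$. This proves (a).

For (b), take $r:=\exp(-N^8)$ and cover $\T^d$ by balls $I(x,r)$ with bounded overlap. The balls with $\Phi(x,r)<-N^3$ lie in $\{u<-N^3\}$. That set has measure at most $C'e^{-N^3/C'}$, because $c(u)>0$.

For each remaining ball, \eqref{eq:J} gives $J(x,r)\le C'N^{-5}$. By \eqref{eq:Dem}, on $I(x,r)$ we then have
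$$
g\le\max\{\Phi(x,2r),-m/2\}+C'N^{-8}\le\Phi(x,r)+C'N^{-5}.
$$
Thus $u<g-1/N$ implies $u<\Phi(x,r)-1/(2N)$. By Lemma \ref{lm:JN}, this happens on a fraction at most $C'e^{-N^4/C'}$ of the ball. Summing over the balls proves (b).

If $P$ is constant, let $W$ be empty. Otherwise let $W$ be the image in $\T^d$ of
$$
\{x\in[-1,2]^d: Ng(x)\in\Z\}.
$$
If $x\notin W^\eta$, then $g$ varies by at most $1/N$ on the connected set $I(x,\eta)$, and (c) follows.

The displayed set is the zero set, in the cube, of a nonzero polynomial of degree at most $C'm^3N\le N^{50}$. By Wongkew's theorem \cite{Wo}, the $\eta$-neighbourhood of a real algebraic hypersurface of degree $D\le1/\eta$ has measure $O(D\eta)$ in a fixed cube. This gives the measure bound in (d). The complexity bounds follow from quantifier elimination, recalled at the start of Section 4.
\end{proof}

\subsection{Choice of the frequency}

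For each large $N$, take $g$ and $W$ from Proposition \ref{pr:model}. Put $Y_0:=\T^d$ and $Y_j:=\{g\le-j\}$ for $1\le j\le N$. By (a),
\begin{equation}\label{eq:Y}
|Y_j|\le C_se^{-sj}\qquad\text{for every }0<s<c(u),
\end{equation}
with $C_s$ independent of $N$.

Let $\eta:=N^{-A}$, where $A=A(d)>50$ will be fixed in a moment. Apply Theorem \ref{th:indep} with $r=d$ and $r=d+1$ to all choices of distinct times in $[0,N]$ and all choices of sets among $Y_0,\dots,Y_N,W^{2\eta}$. Take for $D$ a power of $N$ that exceeds both the complexities and $N^2$ times the number of choices. Its exponent depends only on $d$, and not on $A$.

The excluded frequencies have total measure at most $N^{-2}$. By the Borel--Cantelli lemma, almost every $\omega$ is Diophantine and is excluded for only finitely many $N$. Fix such an $\omega$.

There is then $C_2=C_2(d)$ such that, for $N\geq N_0(u,\omega,s)$ and distinct $k_i\in[0,N]$,
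\begin{align}
\Big|\bigcap_{i=1}^{d}(Y_{j_i}-k_i\omega)\Big|&\le C_s^d\,N^{C_2}e^{-s(j_1+\dots+j_d)},\label{eq:prod}\\
\Big|\bigcap_{i=1}^{d+1}(W^{2\eta}-k_i\omega)\Big|&\le N^{C_2}\eta^{d+1}.\label{eq:tubes}
\end{align}
Fix $A>\max\{C_2,50\}$. If $x+k_i\omega\in W^\eta$ for $d+1$ distinct times, then the set in \eqref{eq:tubes} contains $I(x,\eta)$. This ball has measure comparable to $\eta^d$, which contradicts \eqref{eq:tubes} for large $N$. Therefore
\begin{equation}\label{eq:visits}
\#\{0\le k\le N: x+k\omega\in W^\eta\}\le d\qquad\text{for every }x\in\T^d.
\end{equation}

\subsection{The deviation estimate}

Let $0<s'<s<c(u)$, let $n$ be large and let $t\ge0$. We use the model with $N:=n+\lceil t\rceil$.

By (b), outside a set of measure $ne^{-N^2}$ we have $S_nu\ge S_ng-1$. Take such an $x$. By \eqref{eq:visits}, we can choose $d$ distinct times $k_1,\dots,k_d\in[0,n)$ which include all visits to $W^\eta$ before time $n$. At all other times we use (c). Every term on the left of \eqref{eq:low} is nonpositive, so omitting $d$ of them does not decrease the sum. Hence
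$$
S_nu(x)-n\av u\ge\sum_{i=1}^dg(x+k_i\omega)-Cn^{1-\gamma}\log N.
$$
If the left side is less than $-t$, there are integers $j_i\in[0,N]$ with
$$
x+k_i\omega\in Y_{j_i},\qquad j_1+\dots+j_d\ge t-d-Cn^{1-\gamma}\log N.
$$
There are at most $(N+1)^{2d}$ choices of the $k_i$ and $j_i$. So \eqref{eq:prod} gives
$$
|\{S_nu-n\av u<-t\}|\le\exp\big(-st+Cn^{1-\gamma}\log N\big)+ne^{-N^2},
$$
where $C=C(u,\omega,s)$.

Put $\sigma:=\gamma/2$. Since $\log N\le\log n+1+t/n$, the right side is at most $\exp(-s't+n^{1-\sigma})$ for all large $n$, uniformly in $t$. If $s't\le n^{1-\sigma}$, the bound in (1) is trivial. If $s't>n^{1-\sigma}$, then \eqref{eq:up} rules out $S_nu-n\av u>t$ for large $n$. This proves (1), with $s'$ in place of $s$.

The upper bound in (2) follows at once. For the lower bound we may assume $c(u)<\infty$. Let $\delta'>\delta$. Applying \eqref{eq:up} to $S_{n-1}u(x+\omega)$, we get
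$$
\{u<-\delta'n\}\subset E_n(\delta n)
$$
for large $n$. By the definition of $c(u)$ and the monotonicity of sublevel sets,
$$
\limsup_{n\to\infty}\frac1n\log|\{u<-\delta'n\}|=-c(u)\delta'.
$$
Letting $\delta'\to\delta$ completes the proof.

\section{Proof of Theorem \ref{th:indep}}

In this section $C$ depends only on $d$ and $r$. We use three standard consequences of cylindrical decomposition in a bounded number of variables \cite{BPR}.
\begin{itemize}
\item A set defined by a fixed first-order formula from sets of complexity at most $D$ has complexity at most $D^C$. The bound does not depend on the real coefficients involved.
\item A set of complexity at most $D$ has at most $D^C$ connected components.
\item A semialgebraic map is smooth on an open subset of full measure in its domain.
\end{itemize}

Let $\widetilde Y_i$ be the preimage of $Y_i$ in $[-D-1,D+1]^d$. It has complexity at most $D^C$ and measure at most $D^C\mu_i$. For $\omega\in[0,1]^d$, set
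$$
X_\omega:=\{x\in[0,1]^d:x+k_i\omega\in\widetilde Y_i,\ 1\le i\le r\}.
$$
Suppose that $|X_\omega|\ge v$ on a set of frequencies of measure at least $1/D$, where $v\ge\prod\mu_i\ge e^{-rD}$. It suffices to show that $v\le D^C\prod\mu_i$.

\subsection{A moving box}

Given $\ell=(\ell_1,\dots,\ell_d)\in(0,1]^d$, define sets $X^j_\omega\subset[0,1]^j$ by downward induction. Let $X^d_\omega:=X_\omega$. Let $X^{j-1}_\omega$ consist of the points $x'$ over which the fibre of $X^j_\omega$ contains an open interval of length $\ell_j$. These sets have complexity at most $D^C$, jointly in the point and in $\omega$. The set $X^0_\omega$ is either empty or a single point, of measure one. In the second case we say that $\omega$ has \emph{type} $\ell$.

We claim that if $|X_\omega|\ge v$, then $\omega$ has a type whose entries are powers of $2$ and satisfy
\begin{equation}\label{eq:type}
\ell_1\cdots\ell_d\ge D^{-C}v.
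\end{equation}
Suppose that $\ell_{j+1},\dots,\ell_d$ have been chosen with $\ell_{j+1}\cdots\ell_d\,|X^j_\omega|\ge D^{-C}v$. Let $h(x')\le1$ be the length of the longest interval in the fibre over $x'$. Each fibre has at most $D^C$ components, so
$$
w:=\int h\ge D^{-C}|X^j_\omega|.
$$
The set $\{h<w/2\}$ contributes at most $w/2$ to the integral. The other values of $h$ fall into $O(\log(4/w))\le D^C$ dyadic ranges. So some power of two $\ell_j$ satisfies
$$
\ell_j\,|X^{j-1}_\omega|=\ell_j\,|\{h\ge\ell_j\}|\ge D^{-C}|X^j_\omega|.
$$
The claim follows after $d$ steps.

At most $D^C$ dyadic types satisfy \eqref{eq:type}. Hence we can fix one for which the set $\Theta$ of frequencies of that type has measure at least $D^{-C}$. This set has complexity at most $D^C$.

For $x'\in X^{j-1}_\omega$, let $\beta_j(x',\omega)$ be the least number $\beta$ such that $(\beta,\beta+\ell_j)$ lies in the fibre of $X^j_\omega$ over $x'$. On $U:=(0,1)^d\times\Theta$, define $\varphi=(\varphi_1,\dots,\varphi_d)$ recursively by
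$$
\varphi_j(\xi,\omega):=\beta_j(\varphi_1,\dots,\varphi_{j-1},\omega)+\ell_j\xi_j.
$$
Then $\varphi(\xi,\omega)\in X_\omega$, and the graph of $\varphi$ has complexity at most $D^C$. Wherever $\varphi$ is smooth, $\partial_\xi\varphi$ is triangular and
\begin{equation}\label{eq:det}
\det\partial_\xi\varphi=\ell_1\cdots\ell_d\ge D^{-C}v.
\end{equation}

\subsection{Bounds for the Jacobians}

The map $y_i(\xi,\omega):=\varphi(\xi,\omega)+k_i\omega$ takes its values in $\widetilde Y_i$. Select $d$ of its $2d$ variables and freeze the others. A preimage at which the resulting map is smooth with nonzero Jacobian is isolated in its fibre. Hence each value has at most $D^C$ such preimages. The area formula and Fubini's theorem now give
$$
\int_U|\Delta|\le D^C\mu_i
$$
for every $d\times d$ minor $\Delta$ of the differential of $y_i$.

The same argument in one variable shows that each first partial derivative of $\varphi_j$ has $L^1(U)$ norm at most $D^C$. Since $|U|\ge D^{-C}$, Markov's inequality yields a smooth point at which $F:=\partial_\xi\varphi$ and $G:=\partial_\omega\varphi$ satisfy
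\begin{equation}\label{eq:minors}
\|F\|,\|G\|\le D^C,\qquad
|\Delta|\le D^C\mu_i\ \text{ for every $d\times d$ minor $\Delta$ of }[F,\ G+k_iI].
\end{equation}

\subsection{An interpolation argument}

The last step is a quantitative form of the Chinese remainder theorem.

\begin{lemma}\label{lm:CRT}
If the $k_i\in[-D,D]$ are distinct integers and \eqref{eq:minors} holds for each $i$, then $|\det F|\le D^C\mu_1\cdots\mu_r$.
\end{lemma}

\begin{proof}
Let $Q$ be the unit ball of $\R^d$. Let $Q_i$ be the image of the unit ball of $\R^{2d}$ under $[F,\ G+k_iI]$. This convex set contains both $FQ$ and $(G+k_iI)Q$. By the Cauchy--Binet formula, $|Q_i|\le D^C\mu_i$.

Consider the Lagrange polynomials
$$
e_j(\lambda):=\prod_{l\ne j}\frac{\lambda+k_l}{k_l-k_j}.
$$
Given $z_1,\dots,z_r\in Q$, put $z^*:=\sum_je_j(G)z_j$. The polynomial $e_j-\delta_{ij}$ is divisible by $\lambda+k_i$, and the coefficients of the quotient are bounded by $D^C$. Thus $|z^*|\le D^C$ and $z^*-z_i\in D^CQ_i$ for every $i$.

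Consequently, there is $R\le D^C$ such that the set
$$
Z:=\{(z,z_1,\dots,z_r)\in RQ\times Q^r:\ z-z_i\in RQ_i,\ 1\le i\le r\}
$$
has a fibre containing $z^*+FQ$ over each $(z_1,\dots,z_r)\in Q^r$. Integrating in the two possible orders, we obtain
$$
|\det F|\,|Q|^{r+1}\le|Z|\le|RQ|\prod_{i=1}^r|RQ_i|\le D^C\mu_1\cdots\mu_r.\qedhere
$$
\end{proof}

Combining Lemma \ref{lm:CRT} with \eqref{eq:det} gives $v\le D^C\prod\mu_i$, as required.

\section{Proof of Theorem \ref{th:dos}}

Put $u:=\log|a|$ and fix a Diophantine $\omega$ for which part (1) of Theorem \ref{th:main} holds. Let $0<s<c(u)$. Integrating that estimate, used with a slightly larger exponent, gives
$$
\int_{\T^d}e^{-sS_nu}\le e^{-sn\av u+o(n)}
$$
for large $n$. The integral is then finite for every $n$, since $u$ is bounded above. Apply \eqref{eq:up} to $\log|b|$ and use $\av{\log|a|}>\av{\log|b|}$. We find $\theta>0$ such that
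\begin{equation}\label{eq:moments}
\int_{\T^d}\big(|p_k|^s+|q_k|^s\big)\le Ce^{-\theta k},\qquad k\ge0,
\end{equation}
where
$$
p_k(x):=\prod_{j=0}^{k-1}\frac{b(x+j\omega)}{a(x+j\omega)},\qquad q_k(x):=\frac{p_k(x)}{a(x+k\omega)}.
$$

For almost every $x$ we have $T_{x,L}^{-1}=\sum_{k<L}\Gamma_k$, where $\Gamma_k$ is supported on the $k$-th superdiagonal and has entries $(-1)^kq_k(x+j\omega)$. By \eqref{eq:moments}, its Schatten quasi-norm satisfies
$$
\int_{\T^d}\|\Gamma_k\|_s^s\,dx\le CLe^{-\theta k}.
$$
We sum over $k$, using the triangle inequality if $s\ge1$ and the subadditivity of $\|\cdot\|_s^s$ if $s<1$. This gives $\int\|T_{x,L}^{-1}\|_s^s\,dx\le CL$. Passing to the weak limit, we get $\int|E|^{-s}d\mathcal N(E)<\infty$, and so
$$
\mathcal N([-h,h])\le Ch^s.
$$
The lower limit in the theorem is therefore at least $c(u)$.

For the reverse inequality, assume $c(u)<\infty$ and put $l:=\lceil(\log h)^2\rceil$. Define
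$$
\psi(-j):=(-1)^jp_j(x-j\omega),\qquad 0\le j\le l,
$$
and let $\psi$ vanish elsewhere. Then $\|\psi\|\ge1$. The vector $T_x\psi$ has at most two nonzero entries, namely $a(x)$ and $b(x-(l+1)\omega)\psi(-l)$. By \eqref{eq:moments}, $|\psi(-l)|\le h$ outside a set of measure $Ch^{-s}e^{-\theta l}$. If in addition $|a(x)|\le h$, then $\|T_x\psi\|\le Ch\|\psi\|$.

Repeat this construction in consecutive blocks of length $l+2$. The resulting vectors have disjoint supports, and so do their images. The min-max principle gives
$$
\mathcal N([-Ch,Ch])\ge\frac{|\{|a|\le h\}|-Ch^{-s}e^{-\theta l}}{l+2}.
$$
The subtracted term decays faster than every power of $h$. Since
$$
\liminf_{h\to0+}\frac{\log|\{|a|\le h\}|}{\log h}=c(u),
$$
the theorem follows.

\section{Appendix}

We prove Lemma \ref{lm:JN}. Constants depend only on $d$. After an affine change of variables and of $v$, we may assume that $x=0$, $r=1$, $v\le0$ on $B(0,\kappa)$ and $\sup_{B(0,1)}v=-1$.

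Let $\Lambda:=[-1/(2\sqrt d),1/(2\sqrt d)]$. By the two-constants theorem there is $\vartheta>0$ such that
$$
\sup_{|\zeta|\le1}w\le\vartheta\sup_\Lambda w
$$
for every nonpositive subharmonic $w$ on $\{|\zeta|<2\}$. Applying this in each variable in turn, we find a real point $y\in\Lambda^d$ with $v(y)\ge-\vartheta^{-d}$.

Let $e\in\R^d$ be a unit vector and put $w(\zeta):=v(y+\zeta e)$. This function is subharmonic and nonpositive on $\{|\zeta|<4\}$, and $w(0)\ge-C$. Its Riesz decomposition on this disc shows that its Riesz measure $\mu$ satisfies $\mu(\{|\xi|\le3\})\le C_3$.

The harmonic part of $w$, plus the Green potential of the mass in $\{|\xi|>3\}$, is nonpositive and harmonic on $\{|\zeta|<3\}$. It is at least $w(0)$ at the origin. By Harnack's inequality,
$$
w(\zeta)\ge-C+\int_{|\xi|\le3}\log\frac{|\zeta-\xi|}8\,d\mu(\xi),\qquad|\zeta|\le2.
$$
The integrals $\int_0^2|t-\xi|^{-1/2}dt$ are bounded uniformly in $\xi$. Jensen's inequality therefore gives
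$$
\int_0^2e^{-w(t)/(2C_3)}\,dt\le C.
$$
Since $I(0,1)\subset I(y,2)$, integration in polar coordinates about $y$ proves the lemma.

\end{document}
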